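\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amsfonts, amssymb, url}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\RF}{RF}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}

\title{The complexity of residual finiteness for amalgams of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether an amalgam of two finite rank free groups over a finitely generated subgroup is residually finite. The problem is in fact $\Pi^0_2$-complete, so it is exactly as hard as the same problem for all finitely presented groups. This remains true when the two factors and the two subgroups are fixed, and one of the subgroups has index two. As a consequence, no computable function bounds the residual finiteness growth of all residually finite amalgams of free groups.
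\end{abstract}

\maketitle

A quotient of a group $G$ \emph{detects} an element of $G$ if the image of that element is nontrivial, and $G$ is \emph{residually finite} if each of its nontrivial elements is detected by some finite quotient.
Jankiewicz proved that many Artin groups are residually finite by splitting them as $A*_CB$, where $A,B,C$ are finite rank free groups and $[B:C]=2$ \cite{Jan}. Such an amalgam has an index two subgroup that is a \emph{twisted double} $D(A,C,\beta)$, i.e.\ the amalgam of two copies of $A$ in which the two copies of $C$ are identified by an automorphism $\beta$. She asked when an amalgam, or an HNN extension, of finite rank free groups is residually finite.

The purpose of this paper is to determine the exact difficulty of that question. Recall that a set is $\Pi^0_2$ if it can be defined by a formula $\forall a\exists b\,\Phi$ with $\Phi$ decidable, and it is \emph{$\Pi^0_2$-complete} if moreover every $\Pi^0_2$ set is its preimage under a computable map. Complements of $\Pi^0_2$ sets are called $\Sigma^0_2$.

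\begin{thmx}\label{thm:main}
There exist finite rank free groups $A,B$ and finitely generated subgroups $C<A$ and $C'<B$ with $[B:C']=2$, such that the following sets are $\Pi^0_2$-complete:
\begin{enumerate}
\item the set of isomorphisms $C'\to C$ for which the amalgam $A*_CB$ is residually finite,
\item the set of $\beta\in\Aut(C)$ for which $D(A,C,\beta)$ is residually finite.
\end{enumerate}
The same holds for the HNN extensions of a fixed finite rank free group along a fixed pair of finitely generated subgroups.
\end{thmx}

Thus there is an algorithm that converts any finite presentation into a twisted double, which is residually finite if and only if the presented group is. Neither the residually finite amalgams nor the remaining ones can be recursively enumerated. In particular, residual finiteness of these amalgams is not equivalent to any condition that can be confirmed by a finite computation, nor to the absence of obstructions that can be so confirmed.

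For a group $G$ with a fixed finite generating set, let $\RF_G(n)$ be the least number such that each nontrivial element of length at most $n$ is detected by a quotient of order at most $\RF_G(n)$. This is the \emph{residual finiteness growth} of Bou-Rabee \cite{BR}.

\begin{thmx}\label{thm:growth}
Let $A,C$ be as in Theorem~\ref{thm:main}. For every computable function $f:\N\to\N$ there exists a residually finite twisted double $G=D(A,C,\beta)$ with $\RF_G(n)>f(n)$ for infinitely many $n$.
\end{thmx}

Both theorems rest on a family of graphs of free groups for which we can say precisely when residual finiteness fails. The family is indexed by systems of equations in free groups. A \emph{semidiscrete solution} of a system is a solution in the profinite completion, a specified part of which is discrete; see Definition~\ref{defn:system}.

\begin{thmx}\label{thm:realization}
To each system $\cS$ one can effectively associate the fundamental group $G_\cS$ of a finite graph of finite rank free groups, so that $G_\cS$ is residually finite if and only if $\cS$ has no semidiscrete solution.
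\end{thmx}

Many sufficient conditions for residual finiteness are known in this setting. An amalgam of free groups is residually finite if the edge group is cyclic, by Baumslag \cite{Bau}, or malnormal, by Wise \cite{WisePolygons}. Wise also proved residual finiteness of algebraically clean graphs of free groups \cite{WisePolygons}, and the criteria in \cite{Jan} produce a finite index subgroup of that form. The finite stature criterion of Huang--Wise \cite{HuW} was applied to Artin groups in \cite{JanStature}. Ascending HNN extensions of free groups are residually finite by Borisov--Sapir \cite{BS}. Amalgams of free groups that are not residually finite were constructed by Bhattacharjee \cite{Bha}, Wise \cite{WiseThesis} and Burger--Mozes \cite{BM}.

The closest earlier undecidability results are due to Bridson--Wilton. They showed that one cannot decide whether a compact nonpositively curved square complex has a nontrivial connected finite cover \cite{BW1}, nor whether it has a finite cover in which all lifts of a given hyperplane are clean \cite{BW2}. These statements concern the existence of a single finite quotient. Theorem~\ref{thm:main} requires groups whose residual finiteness depends on infinitely many independent conditions. Finitely presented groups with arbitrarily large residual finiteness growth were first constructed by Kharlampovich--Myasnikov--Sapir \cite{KMS}; their examples are solvable.

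We use several classical ideas. Computations enter through the fiber products of Mihailova, acting on a free group in the manner of Miller \cite{Mil}, and through Higman's embedding theorem. The finite quotients enter through a form of Slobodskoi's theorem \cite{Slo}. Our non-separable subgroups come from a subgroup that is conjugated properly into itself, an observation going back to Blass--Neumann \cite{BN}. The new step is to control the whole orbit of such a subgroup. We do this by mapping the group to finite extensions of small cancellation groups, where the theorems of Wise, Agol and Haglund--Wise apply. We prove nothing about Artin groups themselves. The method also says nothing about amalgams that are hyperbolic, or in which $C$ has finite index in both factors.

Sections~\ref{sec:sc} and~\ref{sec:rf} contain the facts about small cancellation and residual finiteness that we need. In Section~\ref{sec:systems} we define systems and the groups $G_\cS$, and in Section~\ref{sec:realization} we prove Theorem~\ref{thm:realization}. In Section~\ref{sec:encoding} we construct systems that encode computations. Theorems~\ref{thm:main} and~\ref{thm:growth} are deduced in Section~\ref{sec:amalgams}.

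%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Small cancellation}\label{sec:sc}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
This section provides a supply of separable subgroups of small cancellation groups.

\subsection{Basic definitions}
Let $\Gamma=\langle X\mid R\rangle$ be a finite presentation with cyclically reduced relators, and let $R^*$ consist of the cyclic permutations of the relators and of their inverses. A \emph{piece} is a common prefix of two distinct elements of $R^*$. The presentation is $C'(1/20)$ if every piece that is a prefix of $r\in R^*$ has length less than $|r|/20$. A word is \emph{Dehn reduced} if it is freely reduced and none of its subwords is a prefix of some $r\in R^*$ of length greater than $|r|/2$. Geodesic words are Dehn reduced.

\begin{thm}\label{thm:sc}
Let $\Gamma=\langle X\mid R\rangle$ be a finite $C'(1/20)$ presentation.
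\begin{enumerate}
\item A nonempty freely reduced word that is trivial in $\Gamma$ has a subword which is a prefix of some $r\in R^*$ of length greater than $\frac{17}{20}|r|$.
\item The group $\Gamma$ is hyperbolic, and its quasiconvex subgroups are separable.
\end{enumerate}
\end{thm}

Part (1) is Greendlinger's lemma \cite[Thm V.4.4]{LS}, and it implies hyperbolicity. The group $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex \cite{WiseSC}, so it is virtually compact special \cite{Agol}, and its quasiconvex subgroups are separable by \cite{HW}.

\subsection{Full sets of generators}
For $Y\subseteq X$, a \emph{$Y$-word} is a word in $Y^{\pm1}$. We say that $Y$ is \emph{full} if every $r\in R^*$ that contains a $Y$-word of length at least $|r|/3$ is itself a $Y$-word. The empty set is full.

\begin{lem}\label{lem:full}
Let $\Gamma=\langle X\mid R\rangle$ be a finite $C'(1/20)$ presentation and let $Y\subseteq X$ be full. Then every Dehn reduced word representing an element of $\langle Y\rangle$ is a $Y$-word, and $\langle Y\rangle$ is separable in $\Gamma$.
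\end{lem}

\begin{proof}
Suppose that $w$ is Dehn reduced, represents an element of $\langle Y\rangle$, and is not a $Y$-word. After deleting a suffix, we can assume that the last letter of $w$ is not in $Y^{\pm1}$. Let $z$ be a shortest $Y$-word representing $w^{-1}$. Then $wz$ is freely reduced, so it has a subword $u$ that is a prefix of some $r\in R^*$ with $|u|>\frac{17}{20}|r|$.

Write $u=u_1u_2$, where $u_1$ lies in $w$ and $u_2$ lies in $z$. Since $|u_1|\leq |r|/2$, we have $|u_2|>|r|/3$. Hence $r$ is a $Y$-word. If $u_1$ were nonempty it would contain the last letter of $w$, so $u_1$ is empty. Replacing $u$ by the inverse of the rest of $r$ now shortens $z$, which is a contradiction.

In particular, every geodesic word representing an element of $\langle Y\rangle$ is a $Y$-word. Thus $\langle Y\rangle$ is quasiconvex, and it is separable by Theorem~\ref{thm:sc}(2).
\end{proof}

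Our relators will be built from the following words.

\begin{lem}\label{lem:words}
For every $m\geq1$ one can compute a number $L\geq 2$ and positive words $W_0,\dots,W_{m+1}$ in letters $k_0,\dots,k_m$, each of length at least $100L$, such that
\begin{enumerate}
\item every subword of length $L$ of any $W_i$ contains all of $k_0,\dots,k_m$,
\item no word of length $L$ has two occurrences in the list $W_0,\dots,W_{m+1}$.
\end{enumerate}
These words freely generate a free subgroup of $F(k_0,\dots,k_m)$.
\end{lem}

\begin{proof}
Let $q=1000(m+2)$ and $L=9q$. Let $W_i$ be the product of the blocks $k_0^jk_1\cdots k_m$ over $q+1000i<j\leq q+1000(i+1)$. Each block has length between $q$ and $3q$, so $|W_i|\geq 100L$ and every subword of length $L$ contains two consecutive blocks. The exponent of $k_0$ in the second of them determines where the subword occurs. This gives (1) and (2). By (2), fewer than $L$ letters cancel at each end of each factor in a reduced product of the $W_i^{\pm1}$, which gives the last claim.
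\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Residual finiteness}\label{sec:rf}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The profinite topology}
We give every group $G$ its profinite topology and write $\widehat G$ for its profinite completion. A subgroup is \emph{separable} if it is closed, and $G$ is residually finite if and only if the trivial subgroup is separable. In that case we view $G$ as a dense subgroup of $\widehat G$. We use the same symbol for a homomorphism and for its continuous extension to the completions.

We use the following standard facts without further comment. A retract of a residually finite group is closed, and the topology induced on it is its own profinite topology. A closed subset of a finite index subgroup of $G$ is closed in $G$. Residual finiteness passes to subgroups, finite index overgroups and free products. If $V$ is finitely generated, then the completion of $V\rtimes\Lambda$ is $\widehat V\rtimes\widehat\Lambda$.

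We say that subsets $X_1,\dots,X_n$ of $G$ are \emph{profinitely disjoint} if their images in some finite quotient of $G$ have no point common to all of them. The same is then true in every finer finite quotient.

\begin{lem}\label{lem:compact}
If the intersection of the closures of $X_1,\dots,X_n$ in $\widehat G$ is empty, then $X_1,\dots,X_n$ are profinitely disjoint.
\end{lem}

\begin{proof}
Otherwise the intersections of the images in the finite quotients form an inverse system of nonempty finite sets. A point of its limit lies in all the closures.
\end{proof}

\subsection{Residual finiteness of an HNN extension}
The next lemma is well known.

\begin{lem}\label{lem:hnn}
Let $G_0$ be residually finite and let $H<G_0$. The group
\[G=\langle G_0,s\mid shs^{-1}=h\text{ for all }h\in H\rangle\]
is residually finite if and only if $H$ is separable in $G_0$.
\end{lem}

\begin{proof}
Suppose $x\in G_0-H$ lies in the closure of $H$. Then $[s,x]$ is nontrivial by Britton's lemma, and it is trivial in every finite quotient of $G$.

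Suppose now that $H$ is separable. The nontrivial elements of $G_0$ are detected through the retraction $G\to G_0$. Any other nontrivial element has the form $x_0s^{e_1}x_1\cdots s^{e_n}x_n$ with $n\geq1$, all $e_j\neq0$, and $x_1,\dots,x_{n-1}\in G_0-H$. Choose a finite quotient $\pi$ of $G_0$ with $\pi(x_j)\notin\pi(H)$ for $0<j<n$. By Britton's lemma, our element is nontrivial in the HNN extension of $\pi(G_0)$ in which $s$ centralizes $\pi(H)$. That group is virtually free, hence residually finite.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Systems of equations and their groups}\label{sec:systems}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Here we construct the group $G_\cS$. We begin with a free-by-free group and then add two stable letters.

\subsection{Systems}

\begin{defn}\label{defn:system}
A \emph{system} $\cS$ consists of finite rank free groups $\Lambda,P,V_1,\dots,V_m$ with $m\geq1$, homomorphisms $\gamma:\Lambda\to P$ and $l_i,r_i:\Lambda\to V_i$, and elements $g_i\in V_i$. For $\lambda\in\widehat\Lambda$ we write
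\[x_i(\lambda)=l_i(\lambda)\,g_i\,r_i(\lambda)^{-1}\in\widehat V_i.\]
A \emph{semidiscrete solution} of $\cS$ is an element $\lambda\in\widehat\Lambda$ such that
\[x_1(\lambda)=1,\ \dots,\ x_m(\lambda)=1\qquad\text{and}\qquad\gamma(\lambda)\in P.\]
\end{defn}

We fix a system $\cS$ until the end of Section~\ref{sec:realization}, and extend the notation to the indices $0$ and $m+1$. Let $V_0$ be a copy of $\Lambda$ with an isomorphism $l_0:\Lambda\to V_0$. Let $V_{m+1}=P$ and $l_{m+1}=\gamma$. For $i=0$ and $i=m+1$, let $r_i$ and $g_i$ be trivial. Thus $x_0=l_0$ and $x_{m+1}=\gamma$.

\subsection{The free-by-free group}
Let
\[V=V_0*\dots*V_{m+1}\qquad\text{and}\qquad F=V*F(y_0,\dots,y_{m+1}).\]
For $\lambda\in\Lambda$, let $\theta_\lambda$ be the endomorphism of $F$ given by
\[
\theta_\lambda(v)=l_i(\lambda)\,v\,l_i(\lambda)^{-1}\ \text{ for }v\in V_i,\qquad
\theta_\lambda(y_i)=l_i(\lambda)r_i(\lambda)^{-1}\,y_i\,r_i(\lambda)l_i(\lambda)^{-1}.
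\]
For $v\in V_i$ it sends $vy_iv^{-1}$ to $v'y_iv'^{-1}$, where $v'=l_i(\lambda)vr_i(\lambda)^{-1}$. It follows that $\theta_\lambda\theta_\mu=\theta_{\lambda\mu}$, so we can form the semidirect product $F\rtimes\Lambda$, in which $\lambda f\lambda^{-1}=\theta_\lambda(f)$. It contains the residually finite subgroup
\[\Delta=V\rtimes\Lambda.\]

Set $k_i=g_iy_ig_i^{-1}$, so that $F=V*F(k_0,\dots,k_{m+1})$. Define maps $p_i:\Delta\to V$ by
\[p_i(v\lambda)=v\,x_i(\lambda)\qquad(v\in V,\ \lambda\in\Lambda).\]
The same formula extends $p_i$ to a continuous map $\widehat\Delta\to\widehat V$. For $d\in\Delta$ we have
\begin{equation}\label{eq:conj}
dk_id^{-1}=p_i(d)\,y_i\,p_i(d)^{-1}.
\end{equation}
Distinct elements of $V$ conjugate $y_i$ to distinct elements of $F$. Hence the fibers of $p_i$ in $\Delta$ are the left cosets of the centralizer of $k_i$ in $\Delta$, which is
\begin{equation}\label{eq:centralizer}
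\Delta_i=p_i^{-1}(g_i)=\{g_i\,x_i(\lambda)^{-1}\lambda:\lambda\in\Lambda\}.
\end{equation}
The relation that expresses $\lambda k_i\lambda^{-1}$ as an element of $F$ says exactly that $k_i$ commutes with $g_ix_i(\lambda)^{-1}\lambda$. Therefore
\begin{equation}\label{eq:presentation}
F\rtimes\Lambda=\langle\Delta,k_0,\dots,k_{m+1}\mid [k_i,\Delta_i]=1\text{ for all }i\rangle.
\end{equation}

\subsection{The group $G_\cS$}
Let $L$ and $W_0,\dots,W_{m+1}$ be given by Lemma~\ref{lem:words}. Note that these words do not involve $k_{m+1}$. Define
\begin{align*}
G_0&=\langle F\rtimes\Lambda,\,t\mid tk_it^{-1}=W_i(k_0,\dots,k_m)\text{ for }0\leq i\leq m+1\rangle,\\
H&=\langle V_0,y_0,\dots,y_m\rangle<F,\\
G_\cS&=\langle G_0,\,s\mid shs^{-1}=h\text{ for all }h\in H\rangle.
\end{align*}
The group $G_\cS$ is a multiple HNN extension of $F$. Its stable letters are $s$, $t$ and a basis of $\Lambda$, and all the associated subgroups are finitely generated. So $G_\cS$ is the fundamental group of a finite graph of finite rank free groups, which can be computed from $\cS$.

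%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Residual finiteness of $G_\cS$}\label{sec:realization}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The statement of the Separability Theorem}
By Lemma~\ref{lem:hnn}, Theorem~\ref{thm:realization} follows from the next statement, whose proof occupies this section.

\begin{thm}\label{thm:separability}
The group $G_0$ is residually finite. The subgroup $H$ is separable in $G_0$ if and only if $\cS$ has no semidiscrete solution.
\end{thm}

One implication is short.

\begin{lem}\label{lem:nonseparable}
Suppose $\cS$ has a semidiscrete solution $\hat\lambda$, and let $p=\gamma(\hat\lambda)\in P$. Then $py_{m+1}p^{-1}$ lies in the closure of $H$ in $G_0$, but not in $H$.
\end{lem}

\begin{proof}
Let $\pi$ be a finite quotient of $G_0$, and let $K=\langle k_0,\dots,k_{m+1}\rangle$. We have
\[tKt^{-1}<\langle k_0,\dots,k_m\rangle<K.\]
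The two outer groups have images of the same order, so $\pi(k_{m+1})\in\pi\langle k_0,\dots,k_m\rangle$.

Since $\Lambda$ is dense in $\widehat\Lambda$, there is $\lambda\in\Lambda$ with $\pi(\gamma(\lambda))=\pi(p)$ and $\pi(x_i(\lambda))=1$ for $1\leq i\leq m$. We also have $x_0(\lambda)\in V_0$. By \eqref{eq:conj}, $\pi(\lambda k_i\lambda^{-1})\in\pi(H)$ for $0\leq i\leq m$. Thus
\[\pi(py_{m+1}p^{-1})=\pi(\lambda k_{m+1}\lambda^{-1})\in\pi(H).\]
On the other hand $py_{m+1}p^{-1}\notin H$, since the exponent sum of $y_{m+1}$ in $F$ vanishes on $H$.
\end{proof}

\subsection{Finite quotients of $\Delta$}
For $0\leq i\leq m$, let
\[U_i=\{d\in\Delta: p_i(d)\in V_0\}.\]
This set is a union of left cosets of $\Delta_i$, and $V_0U_i=U_i$. By \eqref{eq:conj}, $dk_id^{-1}\in H$ for every $d\in U_i$.

\begin{lem}\label{lem:closed}
\
\begin{enumerate}
\item The subsets $V_0$, $\Delta_i$ and $U_i$ are closed in $\Delta$.
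\item A left coset of $\Delta_0$ and a left coset of $\Delta_1$ either meet in exactly one point, or are profinitely disjoint.
\item Suppose $\cS$ has no semidiscrete solution. Then for every $d\in\Delta$ the sets $U_0,\dots,U_m,d\Delta_{m+1}$ are profinitely disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The subgroup $V_0$ is closed in $V$, the subgroup $V$ is closed in $\Delta$, and each $p_i$ is continuous.

(2) The cosets are $p_0^{-1}(\omega_0)$ and $p_1^{-1}(\omega_1)$ for some $\omega_0,\omega_1\in V$. If they are not profinitely disjoint, then by Lemma~\ref{lem:compact} their closures contain a common point $v\lambda$, where $v\in\widehat V$ and $\lambda\in\widehat\Lambda$. Any such point satisfies $vx_0(\lambda)=\omega_0$ and $vx_1(\lambda)=\omega_1$, so
\[x_1(\lambda)^{-1}x_0(\lambda)=\omega_1^{-1}\omega_0.\]
Applying the retraction $\widehat V\to\widehat V_0$, we see that $x_0(\lambda)$ is the image of $\omega_1^{-1}\omega_0$ in $V_0$. Since $x_0$ is an isomorphism, $\lambda$ belongs to $\Lambda$ and is uniquely determined. Then $v=\omega_0x_0(\lambda)^{-1}$ belongs to $V$ and is also uniquely determined. So the cosets meet exactly in $v\lambda$.

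(3) Otherwise, by Lemma~\ref{lem:compact}, there is $v\lambda\in\widehat\Delta$ with
\[vx_i(\lambda)\in\widehat V_0\ \text{ for }0\leq i\leq m,\qquad v\gamma(\lambda)=p_{m+1}(d)\in V.\]
The case $i=0$ gives $v\in\widehat V_0$. For $1\leq i\leq m$, the retraction $\widehat V\to\widehat V_i$ then gives $x_i(\lambda)=1$. The retraction $\widehat V\to\widehat P$ gives $\gamma(\lambda)\in P$. So $\lambda$ is a semidiscrete solution.
\end{proof}

If $\bar\Delta$ is a quotient of $\Delta$, we indicate images in $\bar\Delta$ by a bar. A finite quotient $\bar\Delta$ is \emph{good} if $\bar\Delta_0\cap\bar\Delta_1=\{1\}$.

\begin{lem}\label{lem:good}
Every finite quotient of $\Delta$ factors through a good one.
\end{lem}

\begin{proof}
Let $J$ be the kernel of the given quotient. Choose a finite index normal subgroup $\Lambda'$ of $\Lambda$ such that $J$ contains $\Lambda'$, and contains $l_i(\Lambda')$ and $r_i(\Lambda')$ for every $i$. Let $V_0'=V_0/l_0(\Lambda')$, and let $V_i'=V_i/(V_i\cap J)$ for $i\geq1$. These are finite groups on which $\Lambda'$ acts trivially, so
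\[\Delta'=(V_0'*\dots*V_{m+1}')\rtimes\Lambda/\Lambda'\]
is a quotient of $\Delta$. The map $\Delta\to\Delta/J$ factors through $\Delta'$.

The elements in \eqref{eq:centralizer} with $\lambda\in\Lambda'$ are trivial in $\Delta'$. Hence $\Delta_0$ and $\Delta_1$ have finite images in $\Delta'$. Suppose that $l_0(\lambda)^{-1}\lambda\in\Delta_0$ and $g_1x_1(\mu)^{-1}\mu\in\Delta_1$ have the same image. Then the image of $l_0(\lambda)$ lies in $V_0'\cap V_1'=\{1\}$, so $\lambda\in\Lambda'$ and the common image is trivial.

The group $\Delta'$ is virtually free, hence residually finite. So it has a finite quotient that is finer than $\Delta/J$ and is injective on the union of the images of $\Delta_0$ and $\Delta_1$. That quotient is good.
\end{proof}

\subsection{Small cancellation quotients of $G_0$}
Killing $t$ and all the $k_i$ defines a retraction $G_0\to\Delta$. Let $N$ be its kernel.

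We introduce a \emph{letter} $t_d$ for each $d\in\Delta$, and a letter $k_{i,d}$ for each $0\leq i\leq m+1$ and each coset $d\Delta_i$. Thus $k_{i,d}=k_{i,d'}$ if and only if $d\Delta_i=d'\Delta_i$. The letters $t_d$ and $k_{i,d}$ represent the elements $dtd^{-1}$ and $dk_id^{-1}$, and these elements generate $N$. The words
\[\rho_{i,d}=t_d\,k_{i,d}\,t_d^{-1}\,W_i(k_{0,d},\dots,k_{m,d})^{-1}\qquad(0\leq i\leq m+1,\ d\in\Delta)\]
are trivial in $N$.

Given a finite quotient $\bar\Delta$, we define letters $t_\delta,k_{i,\delta}$ and words $\rho_{i,\delta}$ for $\delta\in\bar\Delta$ in the same way, using the cosets of $\bar\Delta_i$. Let $\bar N$ be the group with these letters as generators and these words as relators. The group $\bar\Delta$ acts on $\bar N$ by left multiplication on the subscripts $\delta$. By \eqref{eq:presentation} and the definition of $G_0$, the assignments $k_i\mapsto k_{i,1}$ and $t\mapsto t_1$ extend $\Delta\to\bar\Delta$ to a homomorphism
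\[\phi:G_0\to\bar N\rtimes\bar\Delta.\]
If a word $w$ represents $x\in N$, then $\phi(x)$ is represented by the word $\bar w$ obtained by replacing each subscript $d$ with $\bar d$.

Let $T=\bar U_0\cap\dots\cap\bar U_m$, and define a set of generators of $\bar N$ by
\[Y=\{k_{i,\delta}:0\leq i\leq m,\ \delta\in\bar U_i\}\cup\{k_{m+1,\delta},\,t_\delta:\delta\in T\}.\]
For $i\leq m$ the set $\bar U_i$ is a union of cosets of $\bar\Delta_i$, so $k_{i,\delta}\in Y$ if and only if $\delta\in\bar U_i$.

\begin{prop}\label{prop:quotient}
Suppose $\bar\Delta$ is good.
\begin{enumerate}
\item The presentation of $\bar N$ is $C'(1/20)$, and $Y$ is full.
\item The set $\langle Y\rangle\bar V_0$ is a separable subgroup of $\bar N\rtimes\bar\Delta$. It contains $\phi(H)$ and meets $\bar N$ in $\langle Y\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $r$ be a cyclic permutation of $\rho_{i,\delta}^{\pm1}$. Every subword of $r$ of length $3L$ contains a subword $u$ of $W_i(k_{0,\delta},\dots,k_{m,\delta})^{\mp1}$ of length $L$. By Lemma~\ref{lem:words}(1), $u$ involves all of $k_{0,\delta},\dots,k_{m,\delta}$.

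Suppose $u$ also occurs in the cyclic word $\rho_{j,\delta'}^{\pm1}$. As $u$ contains no letter $t_{\delta'}^{\pm1}$, it occurs within the part coming from $W_j$. The words $W_i,W_j$ are positive, so the two signs agree. By Lemma~\ref{lem:words}(2), $i=j$ and the two positions agree. Moreover $k_{0,\delta}=k_{0,\delta'}$ and $k_{1,\delta}=k_{1,\delta'}$, so $\delta=\delta'$ because $\bar\Delta$ is good. It follows that pieces have length less than $3L$, while $|r|>100L$.

If $r$ contains a $Y$-word of length at least $|r|/3$, then by the first paragraph $k_{0,\delta},\dots,k_{m,\delta}$ all lie in $Y$. Hence $\delta\in T$, and $r$ is a $Y$-word.

(2) Each $\bar U_i$ is invariant under left multiplication by $\bar V_0$, so $\bar V_0$ preserves $Y$. Thus $\langle Y\rangle\bar V_0$ is a subgroup meeting $\bar N$ in $\langle Y\rangle$. For $i\leq m$ we have $y_i=g_i^{-1}k_ig_i$ and $p_i(g_i^{-1})=1$, so $g_i^{-1}\in U_i$ and $\phi(y_i)\in Y$. Hence the subgroup contains $\phi(H)$. By Lemma~\ref{lem:full}, $\langle Y\rangle$ is closed in the finite index subgroup $\bar N$. So $\langle Y\rangle\bar V_0$ is a finite union of closed cosets.
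\end{proof}

\begin{prop}\label{prop:dehn}
Let $w$ be a shortest word in the letters $t_d,k_{i,d}$ representing a given element of $N$. Then $\bar w$ is Dehn reduced for every sufficiently fine good quotient $\bar\Delta$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of $d\in\Delta$ such that $w$ involves both $k_{0,d}$ and $k_{1,d}$. By Lemma~\ref{lem:closed}(2), $\Omega$ is finite. Every sufficiently fine finite quotient has the following properties.
\begin{enumerate}
\item[(a)] If $w$ involves $k_{0,d}$ and $k_{1,d'}$, and the cosets $d\Delta_0$ and $d'\Delta_1$ are disjoint, then their images are disjoint.
\item[(b)] The map on letters is injective on the finite set of letters involved in $w$ or in some $\rho_{i,d}$ with $d\in\Omega$.
\end{enumerate}
Indeed, (a) follows from Lemma~\ref{lem:closed}(2), and (b) follows from Lemma~\ref{lem:closed}(1) and the residual finiteness of $\Delta$. Let $\bar\Delta$ be a good quotient satisfying (a) and (b).

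By (b), $\bar w$ is freely reduced. Suppose that $w$ has a subword $u$ such that $\bar u$ is more than half of a cyclic permutation of $\rho_{i,\delta}^{\pm1}$. Then $u$ involves letters mapping to $k_{0,\delta}$ and $k_{1,\delta}$. By (a), the two corresponding cosets have a common point $d$, and so $d\in\Omega$. We have $\bar d\in\delta\bar\Delta_0\cap\delta\bar\Delta_1=\{\delta\}$. Thus $\rho_{i,d}$ maps to $\rho_{i,\delta}$, and by (b) the word $u$ is more than half of a cyclic permutation of $\rho_{i,d}^{\pm1}$. This contradicts the minimality of $w$.
\end{proof}

\subsection{Proof of the Separability Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:separability}]
We first show that $G_0$ is residually finite. Elements outside $N$ are detected by finite quotients of $\Delta$. Let $x\in N-\{1\}$ be represented by a shortest word $w$. By Lemma~\ref{lem:good} and Proposition~\ref{prop:dehn}, there is a good quotient for which the nonempty word $\bar w$ is Dehn reduced. By Proposition~\ref{prop:quotient}(1) and Theorem~\ref{thm:sc}, $\phi(x)$ is a nontrivial element of the residually finite group $\bar N\rtimes\bar\Delta$.

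If $\cS$ has a semidiscrete solution, then $H$ is not separable by Lemma~\ref{lem:nonseparable}. Suppose that there is no such solution, and let $x\in G_0-H$. We show that $x$ is not in the closure of $H$.

The retraction $G_0\to\Delta$ maps $H$ onto $V_0$, which is closed in $\Delta$. So we are done unless the image of $x$ lies in $V_0$. In that case we multiply $x$ by an element of $V_0<H$, and assume that $x\in N$. Let $w$ be a shortest word representing $x$. Since $x\notin H$, the word $w$ involves a letter $c$ that is not of the form $k_{i,d}$ with $i\leq m$ and $d\in U_i$.

We claim that $\bar c\notin Y$ for all sufficiently fine $\bar\Delta$. If $c=k_{i,d}$ with $i\leq m$, then $d\notin U_i$. Since $U_i$ is closed, we have $\bar d\notin\bar U_i$ for all sufficiently fine $\bar\Delta$, as needed. Otherwise $c=k_{m+1,d}$ or $c=t_d$ for some $d$. By Lemma~\ref{lem:closed}(3), the coset $\bar d\bar\Delta_{m+1}$ is disjoint from $T$ for all sufficiently fine $\bar\Delta$. Then neither $k_{m+1,\bar d}$ nor $t_{\bar d}$ lies in $Y$. This proves the claim.

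By Lemma~\ref{lem:good} and Proposition~\ref{prop:dehn}, we can now choose a good quotient for which $\bar w$ is Dehn reduced and is not a $Y$-word. By Lemma~\ref{lem:full}, $\phi(x)\in\bar N-\langle Y\rangle$. By Proposition~\ref{prop:quotient}(2), $\phi^{-1}(\langle Y\rangle\bar V_0)$ is a closed subgroup of $G_0$ that contains $H$ and does not contain $x$.
\end{proof}

\begin{remark}
The factor $V_0$ imposes no equation. Its role is to record $\lambda$, so that no nontrivial element of $\Delta$ centralizes $K=\langle k_0,\dots,k_{m+1}\rangle$. Such an element would centralize $t^{-1}Kt$ in every finite quotient but not in $G_0$, and $G_0$ would fail to be residually finite regardless of the solutions of $\cS$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Systems that encode computations}\label{sec:encoding}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
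Fix a standard numbering of programs. The set
\[\mathrm{Tot}=\{e\in\N:\text{program }e\text{ halts on every input }j\in\N\}\]
is $\Pi^0_2$-complete, and in particular it is not $\Sigma^0_2$ \cite[Ch.~IV]{Soa}. The goal of this section is to prove the following.

\begin{thm}\label{thm:encoding}
There is a computable sequence of systems $\cS_e$, which differ only in the element $g_2$, such that $\cS_e$ has no semidiscrete solution if and only if $e\in\mathrm{Tot}$.
\end{thm}

\subsection{Finite quotients and halting}
We need a version of Slobodskoi's theorem \cite{Slo}, see also \cite[Thm 2.1]{BW1}. That theorem is usually stated as an undecidability result, whereas we need a reduction from the halting problem, so we include a proof. It uses Post's monoid \cite{Post} in the manner of Gurevich \cite{Gur}.

Recall that the Steinberg group $\St_4(R)$ of a unital ring $R$ has generators $e_{ij}(a)$, for $a\in R$ and distinct $i,j\in\{1,2,3,4\}$. The relations say that $e_{ij}$ is additive, that $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$ for distinct $i,j,k$, and that $e_{ij}(a)$ commutes with $e_{kl}(b)$ if $j\neq k$ and $i\neq l$. By Krsti\'c--McCool \cite{KM}, $\St_4(R)$ is finitely presented whenever $R$ is a finitely presented ring.

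\begin{prop}\label{prop:slobodskoi}
There exist a finitely presented group $Q_0$ and a computable family of words $w_{e,j}$ in its generators, such that $w_{e,j}$ is detected by a finite quotient of $Q_0$ if and only if program $e$ halts on input $j$.
\end{prop}

\begin{proof}
Take a deterministic one-tape Turing machine which on input $n$ runs program $n$ on input $0$. It stops in a state $q_-$ if that program outputs $0$, and in a state $q_+$ if it outputs any other value. Write a configuration as a word $huqvh$, where $h$ is an end marker, $q$ is the state, $uv$ is the content of the tape, and the head scans the first letter of $v$. Let $\square$ be the blank symbol. An instruction which in state $q$ replaces $a$ by $a'$ and passes to state $q'$ gives the following rules, where $c$ ranges over the tape symbols:
\begin{align*}
qac&\to a'q'c, & qah&\to a'q'\square h &&\text{if the head moves right,}\\
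cqa&\to q'ca', & hqa&\to hq'\square a' &&\text{if the head moves left.}
\end{align*}
Let $M$ be the monoid with these rules as relations, and let $c_n$ be the initial configuration with input $n$. The ring $R=\Z[M]/(q_-)$ is finitely presented, and hence so is the group $Q_0=\St_4(R)$. Using the commutator relation, we can compute a word $z_n$ in the generators of $Q_0$ that represents $e_{12}(c_n)$.

If the machine stops in $q_-$ on input $n$, then $c_n=0$ in $R$, and so $z_n=1$ in $Q_0$.

Suppose it stops in $q_+$, with final configuration $c$. The rules and their inverses take configurations to configurations. At most one rule applies to a given configuration, and none applies to $c$. Hence every word equal to $c_n$ in $M$ is transformed into $c$ by the rules. No rule decreases length, so there are only finitely many such words, and none of them contains $q_-$. Thus the elements of $M$ that are not factors of $c_n$ form an ideal $I$ which has finite complement and contains $q_-$. Then $\bar R=\mathbb F_2[M]/\mathbb F_2[I]$ is a finite quotient of $R$ in which $c_n\neq0$. So $z_n$ has nontrivial image under the natural map $Q_0\to\GL_4(\bar R)$.

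The set $S$ of those $n$ for which $z_n$ is detected by a finite quotient is recursively enumerable. By the recursion theorem with parameters \cite[Ch.~II]{Soa}, we can compute from $(e,j)$ the number $n=n(e,j)$ of a program that does the following. It runs program $e$ on input $j$, and in parallel it enumerates $S$. It outputs $1$ if the first process halts first, and it outputs $0$ if $n$ appears in $S$ first.

The output $0$ is impossible, as it would give both $n\in S$ and $z_n=1$. Hence $n\in S$ implies that program $e$ halts on $j$. Conversely, if program $e$ halts on $j$, then the output is $1$, and so $n\in S$. We take $w_{e,j}=z_{n(e,j)}$.
\end{proof}

\subsection{Quantifying over the inputs}
Let $Q=Q_0*F(a,b)$. Let $X$ consist of $a$, $b$ and the generators of $Q_0$, let $N_Q$ be the kernel of $F(X)\to Q$, and let $\overline{N_Q}$ be the closure of $N_Q$ in $F(X)$. Set $a_e=b^eab^{-e}$ and
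\[E=\langle w_{e,j}\,a_e\,w_{e,j}^{-1}: e,j\in\N\rangle<F(X).\]

\begin{lem}\label{lem:E}
We have $a_e\in E\,\overline{N_Q}$ if and only if $e\notin\mathrm{Tot}$.
\end{lem}

\begin{proof}
Let $Q_1$ be the largest residually finite quotient of $Q_0$. Since $Q_1*F(a,b)$ is residually finite, it is the largest residually finite quotient of $Q$, i.e.\ it equals $F(X)/\overline{N_Q}$. In this group the conjugates of $F(a,b)$ by the elements of $Q_1$ generate their free product. So the elements $qa_eq^{-1}$, for $q\in Q_1$ and $e\in\N$, are distinct and form a basis of a free subgroup. The image of $E$ is generated by a subset of that basis. Therefore it contains $a_e$ if and only if $w_{e,j}=1$ in $Q_1$ for some $j$. Now apply Proposition~\ref{prop:slobodskoi}.
\end{proof}

The HNN extension $\langle X,\tau\mid[\tau,E]=1\rangle$ is finitely generated and recursively presented. By Higman's theorem \cite[Thm IV.7.1]{LS}, it embeds in a finitely presented group $Q'$. Choose a finite generating set $Z$ of $Q'$ that contains $X\cup\{\tau\}$. By Britton's lemma,
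\begin{equation}\label{eq:benign}
F(X)\cap\tau F(X)\tau^{-1}=E\quad\text{in }Q'.
\end{equation}
Consider Mihailova's fiber products
\[M_Q=\{(v,v')\in F(X)^2: v=v'\text{ in }Q\},\qquad M_{Q'}=\{(u,u')\in F(Z)^2:u=u'\text{ in }Q'\}.\]
Each of them is finitely generated, by the pairs $(x,x)$ for generators $x$ and the pairs $(r,1)$ for relators $r$.

\begin{proof}[Proof of Theorem~\ref{thm:encoding}]
Choose finite rank free groups $\Lambda_1,\Lambda_2,\Lambda_3$ and epimorphisms
\[\sigma:\Lambda_1\to F(X),\qquad(u,u'):\Lambda_2\to M_{Q'},\qquad(v,v'):\Lambda_3\to M_Q.\]
Let $\Lambda=\Lambda_1*\Lambda_2*\Lambda_3$ and $P=\Lambda_1*\Lambda_2$, and let $\gamma:\Lambda\to P$ be the retraction killing $\Lambda_3$. Extend each of $\sigma,u,u',v,v'$ to a homomorphism $\Lambda\to F(Z)$ that is trivial on the two other factors. Let $m=3$, let $V_1,V_2,V_3$ be copies of $F(Z)$, and define $\cS_e$ by
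\[
x_1(\lambda)=\big(\tau\sigma(\lambda)\tau^{-1}\big)\,u(\lambda)^{-1},\qquad
x_2(\lambda)=u'(\lambda)\,a_e\,v(\lambda)^{-1},\qquad
x_3(\lambda)=v'(\lambda).
\]
So $g_1=g_3=1$ and $g_2=a_e$. By Lemma~\ref{lem:E}, it suffices to show that $\cS_e$ has a semidiscrete solution if and only if $a_e\in E\,\overline{N_Q}$.

Let $\lambda$ be a semidiscrete solution. The maps $\sigma,u,u'$ factor through $\gamma$, so $\sigma(\lambda)\in F(X)$ and $(u(\lambda),u'(\lambda))\in M_{Q'}$. Let $h=u'(\lambda)\in F(Z)$. The second and third equations give
\[ha_e=v(\lambda)v'(\lambda)^{-1}.\]
The right hand side lies in the closure of $N_Q$ in $\widehat{F(Z)}$, and the left hand side lies in $F(Z)$. Since $F(X)$ is a retract of $F(Z)$, we get $ha_e\in\overline{N_Q}$. In particular $h\in F(X)$. By the first equation, $h=\tau\sigma(\lambda)\tau^{-1}$ in $Q'$. So $h\in E$ by \eqref{eq:benign}, and $a_e\in E\,\overline{N_Q}$.

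Conversely, suppose that $ha_e\in\overline{N_Q}$ for some $h\in E$. Then $(\tau h\tau^{-1},h)\in M_{Q'}$, so there is $p\in P$ with $\sigma(p)=u'(p)=h$ and $u(p)=\tau h\tau^{-1}$. The pair $(ha_e,1)$ lies in the closure of $M_Q$, so it equals $(v(\mu),v'(\mu))$ for some $\mu\in\widehat\Lambda_3$. Then $p\mu$ is a semidiscrete solution.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Residual finiteness of amalgams of free groups}\label{sec:amalgams}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
It remains to replace the graphs of groups of Theorem~\ref{thm:realization} by splittings with a single edge.

\subsection{Splittings with one edge}

\begin{lem}\label{lem:one edge}
Let $F_0$ be a finite rank free group with finitely generated subgroups $E_j,E_j'$ for $1\leq j\leq n$. There exist finite rank free groups $A_0,A,B$ and finitely generated subgroups $C_1,C_2<A_0$, $C<A$ and $C'<B$, with $[B:C']=2$, that have the following property. Given isomorphisms $\psi_j:E_j\to E_j'$, let
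\[G=\langle F_0,t_1,\dots,t_n\mid t_jxt_j^{-1}=\psi_j(x)\text{ for all }j\text{ and }x\in E_j\rangle.\]
Then one can compute isomorphisms $C_1\to C_2$, $C'\to C$ and $\beta:C\to C$, such that the resulting HNN extension of $A_0$ and the resulting amalgam $A*_CB$ are both isomorphic to the free product of $G$ with a free group of rank $n+1$, and $D(A,C,\beta)$ is isomorphic to an index two subgroup of that free product.
\end{lem}

\begin{proof}
Let $A_0=F_0*F(u_1,v_1,\dots,u_n,v_n)$. The $2n$ subgroups $u_jE_ju_j^{-1}$ and $v_jE_j'v_j^{-1}$ generate their free product. Let $C_1$ be generated by the former and $C_2$ by the latter. Let
\begin{align*}
A&=A_0*\langle z\rangle, & C&=C_1*C_2*\langle z\rangle,\\
B&=C_1*\langle\xi\rangle, & C'&=C_1*\xi C_1\xi^{-1}*\langle\xi^2\rangle.
\end{align*}
The subgroup $C'$ consists of the elements of $B$ with even exponent sum in $\xi$.

Define $\psi:C_1\to C_2$ by $\psi(u_jxu_j^{-1})=v_j\psi_j(x)v_j^{-1}$, and consider the HNN extension
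\[\langle A_0,\xi\mid \xi c\xi^{-1}=\psi(c)\text{ for all }c\in C_1\rangle.\]
After replacing each generator $v_j$ by $t_j=v_j^{-1}\xi u_j$, this becomes $G*F(\xi,u_1,\dots,u_n)$.

Define $C'\to C$ by $c\mapsto c$ and $\xi c\xi^{-1}\mapsto\psi(c)$ for $c\in C_1$, and by $\xi^2\mapsto z$. Eliminating $z$ from the presentation of $A*_CB$ gives the above HNN extension. Finally, the kernel of the map $A*_CB\to B/C'$ that kills $A$ is the amalgam of $A$ and $\xi A\xi^{-1}$ over $C$. It is isomorphic to $D(A,C,\beta)$, where $\beta(c)=\xi^{-1}c\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A finitely presented group is residually finite if and only if for every word there exists either a derivation of that word from the relators, or a homomorphism to a finite group detecting it. So all the sets in the statement are $\Pi^0_2$.

By Theorems~\ref{thm:realization} and~\ref{thm:encoding}, $G_{\cS_e}$ is residually finite if and only if $e\in\mathrm{Tot}$. The group $F$, the automorphisms $\theta_\lambda$ and the subgroup $H$ do not depend on $e$. Only the elements $k_i=g_iy_ig_i^{-1}$ do. Let $F'$ be a copy of $F$, with the copy of $y_i$ denoted by $y_i'$. Let $\eta_e:F'\to F$ be the isomorphism which identifies the two copies of $V$ and sends $y_i'$ to $k_i$. Consider the multiple HNN extension of $F_0=F*F'$ with the following stable letters:
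\begin{itemize}
\item each basis element $\lambda$ of $\Lambda$, inducing $\theta_\lambda:F\to F$,
\item $s$, inducing the identity of $H$,
\item $t'$, inducing $y_i'\mapsto W_i(y_0',\dots,y_m')$ on $\langle y_0',\dots,y_{m+1}'\rangle$,
\item $\zeta$, inducing $\eta_e:F'\to F$.
\end{itemize}
None of the associated subgroups depends on $e$. Eliminating $F'$ and setting $t=\zeta t'\zeta^{-1}$, we see that this group is $G_{\cS_e}*\langle\zeta\rangle$.

Now apply Lemma~\ref{lem:one edge}. Each of the three resulting groups is residually finite if and only if $G_{\cS_e}$ is. This gives a computable reduction of $\mathrm{Tot}$ to each of the three sets.
\end{proof}

\subsection{Residual finiteness growth}
We generate $D(A,C,\beta)$ by the two copies of a fixed basis of $A$.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Membership in $C<A$ is decidable, so the normal form theorem for amalgams solves the word problem in $D(A,C,\beta)$ uniformly in $\beta$. Hence the following statement $\Phi(\beta,n)$ is decidable: every nontrivial element of $D(A,C,\beta)$ of length at most $n$ is detected by a quotient of order at most $f(n)$.

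If $\Phi(\beta,n)$ holds for all large $n$, then $D(A,C,\beta)$ is residually finite. If the theorem failed for $f$, the converse would also hold. Residual finiteness of $D(A,C,\beta)$ would then be equivalent to the $\Sigma^0_2$ condition $\exists n_0\,\forall n\geq n_0\ \Phi(\beta,n)$. By Theorem~\ref{thm:main}, $\mathrm{Tot}$ would be $\Sigma^0_2$, which is false.
\end{proof}

We finish by noting that no effective list of finitely presented residually finite groups accounts for all the residually finite amalgams. The corollary applies, for instance, to the list of all the groups $\Aut(F_n)$, all ascending HNN extensions of finite rank free groups, and all algebraically clean finite graphs of finite rank free groups.

\begin{cor}
Let $\Gamma_1,\Gamma_2,\dots$ be a computable sequence of finite presentations of residually finite groups. There is a residually finite twisted double $D(A,C,\beta)$ that embeds in none of the $\Gamma_i$ and is not linear over any field.
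\end{cor}

\begin{proof}
Searching in parallel for derivations and for finite quotients solves the word problem in the $\Gamma_i$ uniformly, and computes the function $(i,n)\mapsto\RF_{\Gamma_i}(n)$. Let $G$ be given by Theorem~\ref{thm:growth} for
\[f(n)=2^n+\sum_{i\leq n}\RF_{\Gamma_i}(n^2).\]
An embedding $G\to\Gamma_i$ would give $\RF_G(n)\leq\RF_{\Gamma_i}(cn)$ for some constant $c$. If $G$ were linear, then $\RF_G$ would be bounded by a polynomial \cite{BRM}. In both cases we would have $\RF_G(n)\leq f(n)$ for all large $n$.
\end{proof}

\end{document}
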